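\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\og}{\bar g}
\newcommand{\on}{\bar\nabla}
\newcommand{\oM}{\overline{M}}
\newcommand{\oRic}{\overline{\Ric}}
\newcommand{\oRm}{\overline{\Rm}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
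\numberwithin{equation}{section}

\title{On static vacuum spacetimes with prescribed conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every static conformal structure on $\R\times\Sph^2$ is the conformal infinity of exactly one horizon-free static vacuum spacetime with cosmological constant $-3$. Neither a curvature sign nor a smallness condition is imposed on the boundary data.

The proof starts from a symmetry principle modelled on that of Law for Ricci solitons. The obstruction to extending symmetries from infinity lies in the static $L^2$ kernel of the stability operator, and a sum of squares identity shows that this kernel is always trivial. We also bound the curvature of the conformal compactification in terms of the boundary metric alone. Both of these results hold for boundaries of any genus.
\end{abstract}

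\maketitle
\tableofcontents

\section{Introduction}

Let $(M^3,g)$ be a connected Riemannian manifold, and let $V$ be a positive smooth function on $M$. We call $(M,g,V)$ a \emph{static vacuum triple} if
\begin{equation}\label{eq:static}
\Ric=V^{-1}\nabla^2V-3g,\qquad \Delta V=3V.
\end{equation}
These equations say that $-V^2dt^2+g$ solves the vacuum Einstein equations with cosmological constant $-3$. The basic example is anti-de Sitter space, where $g$ is hyperbolic and $V=\cosh r$. Its conformal boundary is the timelike cylinder $\R\times\Sph^2$ with the round product metric. Other static metrics on this cylinder can be prescribed as Dirichlet data, and the fundamental question is whether a solution then exists and is unique.

For round data, uniqueness goes back to Boucher--Gibbons--Horowitz \cite{BGH}, and was established by means of positive mass theorems in \cite{CH,Qing,Wang}. Anderson--Chru\'sciel--Delay \cite{ACD1} used Anderson's degree theory \cite{And08} to obtain solutions when the boundary metric has nonnegative scalar curvature. In \cite{ACD2} they perturbed solutions that satisfy a nondegeneracy hypothesis. More recent work treats black holes with constant curvature at infinity \cite{Gravel} and squashed boundaries in one dimension higher \cite{CSWMK}. To our knowledge, existence for general data on $\Sph^2$ has remained open, as has uniqueness for non-round data. This paper settles both.

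\textbf{Throughout, $V$ is strictly positive, so there are no horizons.} Some such condition is needed for uniqueness, since the Schwarzschild--anti-de Sitter metrics share their conformal infinity with anti-de Sitter space.

\begin{definition}\label{def:filling}
Let $(\Sigma,\gamma)$ be a closed connected Riemannian surface. A static vacuum triple $(M,g,V)$ is a \emph{static filling} of $(\Sigma,\gamma)$ if $M$ is the interior of a compact manifold $\oM$ with $\partial\oM=\Sigma$, and:
\begin{enumerate}[label=(\roman*)]
\item $x:=1/V$ extends to a smooth boundary defining function on $\oM$;
\item the \emph{optical metric} $\og:=x^2g$ extends to a smooth metric on $\oM$ that induces $\gamma$ on $\Sigma$.
\end{enumerate}
Two static fillings are \emph{equivalent} if there is an isometry between them that preserves $V$ and extends continuously to the identity of $\Sigma$.
\end{definition}

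\begin{remark}
The conformal infinity of a static filling is $(\R\times\Sigma,[-dt^2+\gamma])$. Every static metric $-N^2dt^2+\gamma'$ with $N>0$ is conformal to one of this form. By \cite{CDLS}, requiring the compactification to be only $C^2$ leads to the same class of solutions.
\end{remark}

A static filling determines an Einstein metric $\bg=V^2dt^2+g$ on $\Sph^1\times M$, with $\Ric_{\bg}=-3\bg$. We call a tensor on $\Sph^1\times M$ \emph{static} if it is invariant under the action of $O(2)$ on $\Sph^1$. The stability operator of $\bg$ and its quadratic form are
\[
L\bh=\Delta\bh+2\Rm(\bh),\qquad
\mathcal E[\bh]=\int_{\Sph^1\times M}\big(|\nabla\bh|^2-2\inner{\Rm(\bh)}{\bh}\big),
\]
where $\Delta=\tr\nabla^2$, and the sign of $\Rm$ is such that $\Rm(\bg)=\Ric_{\bg}$. For static tensors, integration over $\Sph^1\times M$ amounts to integration over $M$ with the weight $V$.

\subsection{A symmetry principle}

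Law \cite{Law}, building on Brendle's Killing field method \cite{Brendle}, showed that a steady or expanding Ricci soliton loses at most $d$ of its asymptotic symmetries, where $d$ is the dimension of the weighted $L^2$ kernel of its stability operator. A bound on $d$ is a hypothesis in that work. The same mechanism applies to static fillings, and here no hypothesis is needed.

\begin{theorem}\label{thm:symmetry}
Let $(M,g,V)$ be a static filling of $(\Sigma,\gamma)$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\mathcal E[\bh]>0$ for every nonzero static $\bh\in H^1$ that is trace-free and divergence-free. The operator $L$ has no nonzero static element in its $L^2$ kernel.
\item Every Killing field of $(\Sigma,\gamma)$ extends uniquely to a Killing field of $(M,g)$ that preserves $V$.
\end{enumerate}
\end{theorem}

Earlier nondegeneracy criteria for Einstein metrics impose a sign on part of the curvature tensor; see for instance \cite{Koiso,Biquard,Lee,FKS}. Part (a) comes instead from an exact identity (Proposition \ref{prop:identity}). It combines Koiso's Bochner formula with a Hardy inequality whose weight is $3-|\nabla\log V|^2$. This weight plays a role similar to that of the scalar curvature in the Anderson--Chow estimate \cite{AC}. The extension of symmetries for general conformally compact Einstein metrics was studied by Anderson \cite{And10} by way of unique continuation, which we do not use.

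\subsection{Existence and uniqueness with spherical infinity}

Our main result is the following.

\begin{theorem}\label{thm:main}
Every smooth metric $\gamma$ on $\Sph^2$ has a static filling, and this filling is unique up to equivalence. Its underlying manifold is $\R^3$, and every isometry of $\gamma$ extends to an isometry of the filling.
\end{theorem}

The proof is by the continuity method. Theorem \ref{thm:symmetry}(b) gives uniqueness for the round metric, and Theorem \ref{thm:symmetry}(a) makes the problem locally well posed at every solution. The remaining ingredient is compactness.

\subsection{A curvature estimate}

Compactness theorems for conformally compact Einstein metrics usually assume positivity of the boundary Yamabe class, as in \cite{CGQ}. In the static setting the following estimate holds with no such assumption.

\begin{theorem}\label{thm:estimate}
Let $\mathcal K$ be a $C^\infty$-compact set of metrics on a closed connected surface $\Sigma$. There are constants $C_j=C_j(\mathcal K)$ such that every static filling of every $\gamma\in\mathcal K$ satisfies $|\on^j\oRm|_{\og}\le C_j$ on $\oM$ for all $j\geq0$.
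\end{theorem}

This is proved by blowing up and applying a Liouville theorem for solutions with boundary $\R^2$. That theorem rests on two known ideas. The scalar curvature of $\og$ is superharmonic \cite{BGH,HW}. Also, light cannot take a shortcut through the interior, which forces a form of positivity of energy \cite{Galloway,GW,PSW}. The parabolicity of $\R^2$ lets us combine them without any decay assumption. The spherical topology enters the compactness argument only through a lower bound for $V$. We do not address existence or uniqueness in higher genus.

\subsection*{Structure of the paper}

In \S\ref{sec:geometry}, we study the two conformal metrics $V^{-2}g$ and $V^2g$.

In \S\ref{sec:symmetry}, we prove Theorem \ref{thm:symmetry} and deduce uniqueness for round data.

In \S\ref{sec:estimates}, we prove Theorem \ref{thm:estimate} and compactness for fillings of $\Sph^2$.

In \S\ref{sec:main}, we carry out the continuity argument and prove Theorem \ref{thm:main}.

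\section{Geometry of static fillings}\label{sec:geometry}

In this section, $(M,g,V)$ is a static filling of $(\Sigma,\gamma)$, and $K$ is the Gauss curvature of $\gamma$. Barred quantities refer to $\og$.

\subsection{The optical metric}

Define
\[
\Phi=V^2-|\nabla V|^2,\qquad \Psi=\nabla^2V-Vg.
\]
The tensor $\Psi$ is trace-free. Its norm will always be taken with respect to $\og$.

\begin{lemma}\label{lem:optical}
On $M$ we have
\begin{equation}\label{eq:optical}
\on^2x=-\tfrac x2\oRic,\qquad \oRic=2x\Psi+2\Phi\og,\qquad |\on x|^2=1-x^2\Phi,\qquad d\Phi=2\Psi(\on x).
\end{equation}
Moreover, $\Psi$ is a Codazzi tensor for $\og$, and
\begin{equation}\label{eq:laplace}
\bar\Delta\Psi=\oRm*\Psi,\qquad \bar\Delta\Phi=-2x^2|\Psi|^2.
\end{equation}
\end{lemma}

\begin{proof}
The last two identities in \eqref{eq:optical} follow from the definitions and $\nabla V=-\on x$. The conformal change formulas read
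\[
\nabla^2V=-x^{-2}\on^2x+x^{-3}|\on x|^2\og,\qquad
\Ric=\oRic+x^{-1}\on^2x+\big(x^{-1}\bar\Delta x-2x^{-2}|\on x|^2\big)\og.
\]
The first gives $\on^2x=-x^2\Psi-x\Phi\og$. Inserting this and $\Ric=x\Psi-2g$ into the second completes the proof of \eqref{eq:optical}.

Write $(a\wedge T)_{ijk}=a_iT_{jk}-a_jT_{ik}$ and $(d^{\on}T)_{ijk}=\on_iT_{jk}-\on_jT_{ik}$. The Schouten tensor of $\og$ is $A=2x\Psi+\frac12\Phi\og$. In dimension three, the Ricci identity gives
\[
d^{\on}\on^2x=-A(\on x)\wedge\og-dx\wedge A=-d(x\Phi)\wedge\og-2x\,dx\wedge\Psi.
\]
Differentiating $\on^2x=-x^2\Psi-x\Phi\og$ produces the same terms together with $-x^2d^{\on}\Psi$. Hence $d^{\on}\Psi=0$. A trace-free Codazzi tensor is divergence-free and satisfies the first equation in \eqref{eq:laplace}. Finally, $\bar\Delta\Phi=2\inner{\Psi}{\on^2x}=-2x^2|\Psi|^2$.
\end{proof}

\begin{lemma}\label{lem:boundary}
The boundary is totally geodesic in $(\oM,\og)$, with inward unit normal $n=\on x$. Both $\Phi$ and $\Psi$ are smooth on $\oM$. Along $\Sigma$, with $a,b$ denoting tangential indices,
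\begin{equation}\label{eq:bc}
\Phi=K,\qquad \Psi_{na}=\tfrac12\partial_aK,\qquad \on_n\Psi_{ab}=\tfrac12\nabla^\gamma_a\nabla^\gamma_bK,\qquad \on_n\Psi_{nn}=-\tfrac12\Delta_\gamma K.
\end{equation}
Moreover, $\Phi\ge\min_\Sigma K$ on $\oM$. In Fermi coordinates, with $s$ the $\og$-distance to $\Sigma$,
\begin{equation}\label{eq:expansion}
\og=ds^2+(1-Ks^2)\gamma+O(s^3),\qquad x=s-\tfrac16Ks^3+O(s^4).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:optical}, $\Phi=\bar R/6$ and $S:=x\Psi$ are smooth on $\oM$, and $|\on x|=1$ and $\on^2x=0$ along $\Sigma$. The Codazzi equation reads $dx\wedge S=x\,d^{\on}S$. So along $\Sigma$ the trace-free tensor $S$ is a multiple of $dx^2$, and therefore vanishes. Thus $\Psi$ is smooth, and all sectional curvatures of $\og$ along $\Sigma$ equal $\Phi$. The Gauss equation gives $\Phi=K$.

The second identity in \eqref{eq:bc} now follows from $d\Phi=2\Psi(\on x)$. The third is the Codazzi equation, and the fourth is its trace. The lower bound for $\Phi$ follows from \eqref{eq:laplace} and the minimum principle. The Jacobi equation and $\partial_s^2x=-\frac x2\oRic(\partial_s,\partial_s)$ give \eqref{eq:expansion}.
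\end{proof}

\subsection{A negatively curved conformal metric}

With respect to $g$, set
\[
U=\log V,\qquad X=\nabla U,\qquad H=\nabla^2U,\qquad P=3-|X|^2,\qquad \Delta_U=\Delta+\nabla_X.
\]
Then \eqref{eq:static} and the weighted Bochner formula give
\begin{equation}\label{eq:U}
\Ric=H+X\otimes X-3g,\qquad \Delta_UU=3,\qquad \Delta_UP=2|X|^2P-2|H|^2.
\end{equation}

\begin{lemma}\label{lem:P}
The function $P$ is bounded below by a positive constant. In particular, $|X|=|\on x|<\sqrt3$.
\end{lemma}

\begin{proof}
The function $P=2+x^2\Phi$ is continuous on $\oM$ and equals $2$ on $\Sigma$. At a negative minimum, \eqref{eq:U} would give $\Delta_UP<0$, which is impossible. So $P\ge0$. Since $(\Delta_U-2|X|^2)P\le0$, the strong maximum principle gives $P>0$.
\end{proof}

\begin{lemma}\label{lem:hadamard}
The metric $\hat g=V^2g$ is complete and has negative sectional curvature. If $\Sigma=\Sph^2$, then $M$ is simply connected, and hence diffeomorphic to $\R^3$.
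\end{lemma}

\begin{proof}
Completeness holds because $g$ is complete and $\inf V>0$. By \eqref{eq:U},
\begin{equation}\label{eq:hat}
\Ric_{\hat g}=2\,dU\otimes dU-6V^{-2}\hat g,\qquad \Delta_{\hat g}U=3V^{-2}.
\end{equation}
A plane with $\hat g$-unit normal $\omega$ therefore has curvature
\[
\tfrac12R_{\hat g}-\Ric_{\hat g}(\omega,\omega)=-V^{-2}P-2\,dU(\omega)^2<0.
\]
By the Cartan--Hadamard theorem, the universal cover of $M$ is $\R^3$, which has one end. If $\Sigma=\Sph^2$, the collar of $\Sigma$ lifts to $|\pi_1(M)|$ distinct ends. So $\pi_1(M)$ is trivial.
\end{proof}

\begin{lemma}\label{lem:universal}
There are universal constants $C,C_j$ such that, on $M$,
\[
|H|_g\le C,\qquad |\on^j\oRm|\le C_jx^{-2-j},\qquad |\Psi|\le Cx^{-3},\qquad x/\sqrt3\le d_{\og}(\cdot,\Sigma)\le Cx.
\]
\end{lemma}

\begin{proof}
Fix $z\in M$. Multiplying $V$ by a constant preserves \eqref{eq:static} and the claimed estimates, so assume $V(z)=1$. Since $|dV|_{\hat g}=|X|<\sqrt3$, we have $\frac12\le V\le\frac32$ on the $\hat g$-ball of radius $\frac14$ about a lift of $z$ to the universal cover. On this ball $dU$ and the curvature of $\hat g$ are bounded, and the injectivity radius is infinite. In harmonic coordinates \cite{JK}, \eqref{eq:hat} is an elliptic system, so all derivatives of $\hat g$ and $U$ are bounded at $z$. This proves the first three estimates. The lower bound for the distance follows from $|\on x|<\sqrt3$.

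Let $d$ be the $g$-distance from $z$. Since $\Ric$ is bounded, $\Delta d^2\le C'$ on $B_g(z,1)$ in the support sense. Consider a maximum point $z'$ of $V-d^2/C'$ on the closed ball. There $V(z')\ge1$, so $\Delta V(z')\ge3$, and $z'$ cannot be an interior point. Hence $V(z')\ge1+1/C'$. In other words, within $\og$-distance $e^{\sqrt3}x(z)$ of any point $z$ there is a point where $x$ is smaller by a definite factor. Iterating gives the upper bound.
\end{proof}

\subsection{Absence of shortcuts}

Since $\Sigma$ is totally geodesic, the double of $(\oM,\og)$ has a $C^{2,1}$ metric. Shortest paths in $\oM$ are geodesics of the double. Each one either lies in $\Sigma$ or meets $\Sigma$ at most at its endpoints. The next lemma is a static version of the null splitting argument of Galloway \cite{Galloway}; compare also \cite{GW,Wylie}.

\begin{lemma}\label{lem:shortcut}
For all $p,q\in\Sigma$ we have $d_{\og}(p,q)=d_\gamma(p,q)$.
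\end{lemma}

\begin{proof}
Write $d_p=d_{\og}(p,\cdot)$. Let $z\in M$, and let $c:[0,\ell]\to\oM$ be a shortest path from $p$ to $z$. Vary $c$ along the fields $(x/x(z))E_i$, where $E_1,E_2$ are parallel orthonormal normal fields. The lengths of the varied curves define a smooth upper support function $f$ for $d_p$ at $z$, with $\on f(z)=c'(\ell)$. By \eqref{eq:optical}, $-x^2\oRic(c',c')=2xx''$ along $c$. So the second variation formula gives
\[
\bar\Delta f(z)\le\frac1{x(z)^2}\int_0^\ell\big(2(x')^2+2xx''\big)=\frac{2x'(\ell)}{x(z)}.
\]
Thus $\bar\Delta d_p-2x^{-1}\inner{\on x}{\on d_p}\le0$ on $M$ in the support sense.

Suppose that a shortest path from $p$ to $q$ meets $M$. Then $d_p+d_q-d_{\og}(p,q)$ is a nonnegative supersolution with a zero in $M$. By Calabi's maximum principle \cite{Calabi}, it vanishes identically. Hence $q$ is the unique farthest point from $p$. So for each $p$ the lemma holds for all $q$ with at most one exception, and by continuity it holds for all $q$.
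\end{proof}

\section{The symmetry principle}\label{sec:symmetry}

In this section, we prove Theorem \ref{thm:symmetry} and apply it to round boundary data.

\subsection{A sum of squares identity}

In this subsection, tensors on $M$ are measured with $g$, and integrals over $M$ are taken with respect to $V\,d\mathrm{vol}_g$. The circle $\Sph^1$ has length $2\pi$ in the coordinate $t$.

A static trace-free tensor has the form $\bh=h-\tau V^2dt^2$, where $h$ is a symmetric tensor on $M$ and $\tau=\tr h$. Define
\[
T_{ijk}=\nabla_ih_{jk}+X_ih_{jk},\qquad Q_{ijk}=T_{ijk}-T_{jik},\qquad (\tr Q)_i=Q_{ijj}.
\]
The orthogonal projection of $Q$ onto tensors of the form $w\wedge g$ has norm $|\tr Q|$. Hence $|Q|\ge|\tr Q|$.

\begin{proposition}\label{prop:identity}
If $\bh\in H^1$ is static, trace-free and divergence-free, then
\begin{equation}\label{eq:identity}
\frac{\mathcal E[\bh]}{2\pi}=\int_M\frac{|Q|^2-|\tr Q|^2}2+|2h(X)+d\tau|^2+P\Big|h-\frac\tau PH\Big|^2+\frac{P^2}2\Big|\nabla\frac\tau P\Big|^2.
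\end{equation}
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:P} and \ref{lem:universal}, all coefficients below are bounded. So each integration by parts extends from compactly supported tensors to $H^1$.

Let $e_0=V^{-1}\partial_t$. Then $\nabla_{e_0}e_0=-X$, and $\nabla_{e_0}Y=\inner XYe_0$ for vector fields $Y$ on $M$. It follows that
\[
|\nabla\bh|^2=|\nabla h|^2+|d\tau|^2+2|h(X)+\tau X|^2,
\]
and that $\dv\bh=0$ is equivalent to
\begin{equation}\label{eq:div}
\dv_Uh:=\dv h+h(X)=-\tau X.
\end{equation}
The curvature tensor of $g$ is determined by its Ricci tensor, and $R_g=-6$. With \eqref{eq:U}, this gives
\begin{equation}\label{eq:Rm3}
\begin{split}
\inner{\Rm_g(h)}h&=2\tau\inner\Ric h-2\inner\Ric{h^2}+3\tau^2-3|h|^2\\
&=2\tau\inner Hh-2\inner H{h^2}+2\tau h(X,X)-2|h(X)|^2-3\tau^2+3|h|^2.
\end{split}
\end{equation}
The curvatures of planes containing $e_0$ are given by $-V^{-1}\nabla^2V=-H-X\otimes X$. Hence
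\[
\inner{\Rm_{\bg}(\bh)}\bh=\inner{\Rm_g(h)}h+2\tau\inner Hh+2\tau h(X,X),
\]
and therefore
\begin{equation}\label{eq:E1}
\begin{split}
\frac{\mathcal E[\bh]}{2\pi}=\int_M&|\nabla h|^2+|d\tau|^2+6|h(X)|^2-4\tau h(X,X)+2\tau^2|X|^2\\
&-8\tau\inner Hh+4\inner H{h^2}+6\tau^2-6|h|^2.
\end{split}
\end{equation}

Next, integration by parts together with \eqref{eq:U} and \eqref{eq:div} gives
\begin{align*}
\int_M|T|^2&=\int_M|\nabla h|^2-P|h|^2,\\
\int_M\nabla_ih_{jk}\nabla_jh_{ik}&=\int_M|\dv_Uh|^2-\inner{\Ric-H}{h^2}+\inner{\Rm_g(h)}h\\
&=\int_M\tau^2|X|^2-|h(X)|^2+3|h|^2+\inner{\Rm_g(h)}h,\\
\int_MX_ih_{jk}\nabla_jh_{ik}&=\int_M\tau h(X,X)-\inner H{h^2}.
\end{align*}
Since $\frac12|Q|^2=|T|^2-\nabla_ih_{jk}\nabla_jh_{ik}-2X_ih_{jk}\nabla_jh_{ik}-|h(X)|^2$, these formulas and \eqref{eq:Rm3} yield
\begin{equation}\label{eq:Q}
\begin{split}
\int_M\tfrac12|Q|^2=\int_M&|\nabla h|^2-P|h|^2+2|h(X)|^2-4\tau h(X,X)-\tau^2|X|^2\\
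&-2\tau\inner Hh+4\inner H{h^2}+3\tau^2-6|h|^2.
\end{split}
\end{equation}
By \eqref{eq:div}, $\tr Q=d\tau+2\tau X$. Thus
\[
\int_M\tfrac12|\tr Q|^2=\int_M\tfrac12|d\tau|^2-3\tau^2+2\tau^2|X|^2.
\]
Combining this with \eqref{eq:E1} and \eqref{eq:Q}, we obtain
\begin{equation}\label{eq:E2}
\frac{\mathcal E[\bh]}{2\pi}=\int_M\frac{|Q|^2-|\tr Q|^2}2+\tfrac32|d\tau|^2+4|h(X)|^2+5\tau^2|X|^2-6\tau\inner Hh+P|h|^2.
\end{equation}

It remains to expand the last three terms of \eqref{eq:identity}. By \eqref{eq:div},
\[
\int_Mh(X,\nabla\tau)=\int_M\tau^2|X|^2-\tau\inner Hh.
\]
Also $\int_MP^2|\nabla(\tau/P)|^2=\int_M|d\tau|^2+\tau^2P^{-1}\Delta_UP$. Using \eqref{eq:U}, we get
\begin{align*}
\int_M|2h(X)+d\tau|^2&=\int_M4|h(X)|^2+|d\tau|^2+4\tau^2|X|^2-4\tau\inner Hh,\\
\int_MP\Big|h-\frac\tau PH\Big|^2&=\int_MP|h|^2-2\tau\inner Hh+\frac{\tau^2|H|^2}P,\\
\int_M\frac{P^2}2\Big|\nabla\frac\tau P\Big|^2&=\int_M\tfrac12|d\tau|^2+\tau^2|X|^2-\frac{\tau^2|H|^2}P.
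\end{align*}
Adding these three lines and comparing with \eqref{eq:E2} proves \eqref{eq:identity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:symmetry}}

\emph{Part (a).} Every term in \eqref{eq:identity} is nonnegative. If $\mathcal E[\bh]=0$, then $\tau=cP$ and $h=cH$ for some constant $c$. But $\tau\in L^2$, $\inf P>0$, and $\bg$ has infinite volume. So $c=0$ and $\bh=0$.

Now let $\bh\in L^2$ be static with $L\bh=0$. Since $\bg$ has bounded geometry, $\bh\in H^j$ for every $j$. Taking the trace and the divergence of the equation gives $(\Delta-6)\tr\bh=0$ and $(\Delta-3)\dv\bh=0$. So $\bh$ is trace-free and divergence-free. As $\mathcal E[\bh]=0$, it vanishes.

\smallskip
\emph{Part (b).} We follow the scheme of \cite{Brendle,Law}. Let $Z_0$ be a Killing field of $\gamma$. Extend it to a field $Z$ on $\oM$ that is independent of $s$ in a Fermi collar, and regard $Z$ as a static field on $\Sph^1\times M$. By \eqref{eq:expansion}, the tensor $\Lie_Z\bg$ and all its covariant derivatives have $\bg$-norm $O(x^2)$. Hence $\Lie_Z\bg\in H^j$ for every $j$. The same is then true of
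\[
(\Delta-3)Z=\dv\Lie_Z\bg-\tfrac12\nabla\tr\Lie_Z\bg.
\]
By the Lax--Milgram theorem, there is a unique $Y\in H^1$ with $(\Delta-3)Y=(\Delta-3)Z$. It is static by uniqueness. It lies in every $H^j$, so it is bounded.

Put $W=Z-Y$. Since $\bg$ is Einstein,
\[
L(\Lie_W\bg)=\Lie_{(\Delta-3)W}\,\bg=0.
\]
Thus $\Lie_W\bg$ is a static element of the $L^2$ kernel of $L$, and it vanishes by (a). So $W$ is a Killing field of $g$ with $W(V)=0$. Since $|Y|_{\og}=O(x)$, the field $W$ extends $Z_0$.

Finally, any such extension is a Killing field of $\og$, so it is smooth on $\oM$. A Killing field that vanishes on a hypersurface is zero, which gives uniqueness. \qed

\subsection{Characterization of anti-de Sitter space}

The following known result \cite{BGH,CH,Qing,Wang} starts the continuity argument. The symmetry principle proves it without a positive mass theorem.

\begin{corollary}\label{cor:round}
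Up to equivalence, the unit round sphere has exactly one static filling.
\end{corollary}

\begin{proof}
Anti-de Sitter space is one filling. Given any filling, the extension map in Theorem \ref{thm:symmetry}(b) is a Lie algebra homomorphism, by uniqueness. It integrates to an action of $SU(2)$ on $\oM$, with finite kernel, that preserves $g$ and $V$. By Lemma \ref{lem:hadamard} and Cartan's fixed point theorem, the action fixes a point $o\in M$. It acts on $T_oM$ through all of $SO(3)$.

Hence $\og=dr^2+f(r)^2g_{\Sph^2}$ and $\Psi=\psi(r)(2dr^2-f^2g_{\Sph^2})$, where $r$ is the $\og$-distance from $o$. Since $\Psi$ is divergence-free, $f^3\psi$ is constant, and evaluating at $o$ shows that $\Psi=0$. By \eqref{eq:optical} and \eqref{eq:bc}, $\Phi=1$, $\og$ is the unit hemisphere, and $x=\cos r$. Every isometry of $\Sph^2$ extends to the hemisphere, so all these fillings are equivalent.
\end{proof}

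\section{A priori estimates}\label{sec:estimates}

In this section, we prove Theorem \ref{thm:estimate} and then bound $V$ from below when $\Sigma=\Sph^2$. Distances and norms refer to $\og$ unless stated otherwise.

\subsection{Regularity under a curvature bound}

\begin{lemma}\label{lem:regularity}
Suppose that a static filling satisfies $|\oRic|+|\Psi|\le\Lambda$, that $\operatorname{inj}(\gamma)\ge1/\Lambda$, and that $|\nabla^j_\gamma K|\le\Lambda_j$ for all $j$. Then $\Sigma$ has a Fermi collar of width $c(\Lambda)>0$. Moreover, each point within distance $D$ of $\Sigma$ lies in a chart of definite size in which $\og$, $x$ and $\Psi$ are bounded in every $C^j$ norm. The size and the bounds depend only on $D$, $j$, $\Lambda$ and the $\Lambda_i$.
\end{lemma}

\begin{proof}
The curvature bound excludes focal points of $\Sigma$ within a definite distance. Suppose the cut locus of $\Sigma$ comes closer than this. Then its nearest point is the midpoint of a geodesic $c$ that meets $\Sigma$ exactly at its two endpoints. Along $c$, the function $x$ solves $x''=-\frac12\oRic(c',c')x$ and vanishes at both ends. By Sturm comparison, $c$ has definite length. This gives the collar.

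In particular, unit balls centred on $\Sigma$ have volume bounded below. By volume comparison and \cite{CGT}, the injectivity radius of the double is bounded below within distance $D$ of $\Sigma$. Fix $p>3$. By \cite{JK} and $L^p$ theory, there are harmonic charts of definite size in which $\og$ is bounded in $W^{2,p}$. At a point of $\Sigma$, we take the first two coordinates even and the third odd under the reflection of the double. On the resulting half chart,
\begin{equation}\label{eq:harmonic}
\og^{kl}\partial_k\partial_l\og_{ij}=-2\oRic_{ij}+\partial\og*\partial\og,\qquad
\og_{a3}=\partial_3\og_{ab}=\partial_3\og_{33}=0\ \text{ on }\Sigma.
\end{equation}

Suppose inductively that $\og$ is bounded in $W^{k,p}$, with $k\ge2$. By \eqref{eq:laplace} and \eqref{eq:bc}, the components of $\Psi$ solve an elliptic system with diagonal principal part. The components $\Psi_{a3}$ satisfy Dirichlet conditions, and the others satisfy Neumann conditions. All covariant derivatives of $K$ are bounded, so the boundary data are at least as regular as the boundary values of $\og$. Hence $\Psi$ is bounded in $W^{k,p}$ on a slightly smaller chart. By \eqref{eq:optical}, the same is then true of $x$, of $\Phi$, and of $\oRic$, in that order. Now \eqref{eq:harmonic} bounds $\og$ in $W^{k+1,p}$. Interior charts are treated in the same way.
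\end{proof}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liouville}
Let $(\oM,\og)$ be a complete connected manifold with boundary, and let $x$ be a boundary defining function such that $(x^{-2}\og,1/x)$ solves \eqref{eq:static}. Assume:
\begin{enumerate}[label=(\roman*)]
\item the boundary is the Euclidean plane, and $d_{\og}$ restricts to the Euclidean distance on it;
\item there is a Fermi collar $[0,s_0]\times\R^2$ on which $\oRm$, $\Psi$ and all their covariant derivatives are bounded;
\item $\Phi\ge0$.
\end{enumerate}
Then $\Phi=0$ and $\Psi=0$.
\end{proposition}

\begin{proof}
The local identities \eqref{eq:optical}--\eqref{eq:bc} apply, with $K=0$. Write $\og=ds^2+k_s$ on the collar, where $k_0=\delta$ is the Euclidean metric. After decreasing $s_0$, we may assume that $k_s$ is uniformly equivalent to $\delta$ and that $\frac12\le\partial_sx\le1$. Set
\[
\sigma(y)=\max_{0\le s\le s_0/2}|\Psi(s,y)|,\qquad y\in\R^2.
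\]
Below, $c$ and $C$ are positive constants independent of $y$.

\smallskip
\textbf{Step 1:} we have $\Phi(s,y)\ge cs\,\sigma(y)^2$ for $s\le s_0/2$.

Let $B=[0,\frac34s_0]\times\{|y'-y|\le s_0\}$. By \eqref{eq:laplace}, $\bar\Delta|\Psi|^2\ge-C|\Psi|^2$. By \eqref{eq:bc}, $\partial_s|\Psi|^2=0$ on the boundary. Reflect $|\Psi|^2$ evenly and apply the local maximum principle \cite[Theorem 9.20]{GT} with exponent $\frac18$. Together with H\"older's inequality, this gives
\[
\sigma(y)^2\le C\Big(\int_B|\Psi|^{1/4}\Big)^8\le C\Big(\int_Bs^{-3/7}\Big)^7\int_Bs^3|\Psi|^2\le C\int_Bs^3|\Psi|^2.
\]

Take a smooth domain $\Omega$ of fixed shape in the collar whose closure is a relative neighborhood of $B$. By Hopf's lemma and Harnack's inequality, the Dirichlet Green function of $\Omega$ satisfies $\mathcal G(z,w)\ge c\,s(z)s(w)$ for $z,w\in B$; compare \cite[Lemma 3.2]{BC}. Since $\Phi\ge0$ and $-\bar\Delta\Phi=2x^2|\Psi|^2$, we obtain $\Phi(z)\ge c\,s(z)\int_Bs^3|\Psi|^2$ for $z\in B$. This proves Step 1.

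\smallskip
\textbf{Step 2:} there is $s_1>0$ such that $\tr_\delta k_s\le2-cs^3\sigma^2$ for $s\le s_1$.

Fix $y$, and let primes denote $\partial_s$. By \eqref{eq:optical}, $|\Phi'|\le2\sigma$. Hence $\Phi\le2s\sigma$ and $|\oRm|\le Cs\sigma$ for $s\le s_0/2$. The boundary is totally geodesic, so the Jacobi equation gives
\begin{equation}\label{eq:k}
|k_s-\delta|\le Cs^3\sigma.
\end{equation}
Let $J=\sqrt{\det k_s}$. The Riccati equation and \eqref{eq:optical} give $(\log J)''\le-\oRic(\partial_s,\partial_s)=2x''/x$. Also $0<x'\le|\on x|\le1-\frac12x^2\Phi$. Integrating by parts, we get
\[
(\log J)'\le2\int_0^s\frac{x''}x=\frac{2(x'-1)}x+2\int_0^s\frac{(x'-1)x'}{x^2}\le-x\Phi.
\]
By Step 1, $\log J\le-cs^3\sigma^2$. With \eqref{eq:k}, this gives
\[
\tr_\delta k_s-2\le2\log J+C|k_s-\delta|^2\le(-cs^3+Cs^6)\sigma^2,
\]
which proves Step 2.

\smallskip
\textbf{Step 3:} conclusion.

Let $\xi\in C_c^\infty(\R^2)$ with $0\le\xi\le s_1$, and let $v\in\R^2$ be a unit vector. Lift each line parallel to $v$ to the graph $\{s=\xi(y)\}$. This changes the line only on a compact set, so by (i) it does not decrease length. Integrate over all these lines and use $\sqrt a-1\le\frac12(a-1)$. We obtain
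\[
\int_{\R^2}\big(k_{\xi}(v,v)-1+(\partial_v\xi)^2\big)\,dy\ge0.
\]
Summing over two orthogonal directions and applying Step 2 gives
\[
c\int_{\R^2}\xi^3\sigma^2\,dy\le\int_{\R^2}|d\xi|^2\,dy.
\]
With a logarithmic cutoff, we can make $\xi=s_1$ on any given disc while the right side is arbitrarily small. Hence $\sigma=0$, and $\Phi$ vanishes near the boundary. As $\Phi$ is nonnegative and superharmonic, it vanishes identically. By \eqref{eq:laplace}, so does $\Psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:estimate}}

We first show that
\begin{equation}\label{eq:C0}
|\oRic|+|\Psi|\le C(\mathcal K).
\end{equation}
Suppose not. Then there are fillings $(M_i,g_i,V_i)$ of metrics $\gamma_i\in\mathcal K$ such that
\[
m_i:=\max_{\oM_i}\big(|\oRic|^{1/2}+|\Psi|^{1/3}\big)\to\infty.
\]
Let the maximum be attained at $z_i$. Replace $V_i$ by $V_i/m_i$. This gives a filling of $m_i^2\gamma_i$ for which the maximum equals $1$. By Lemma \ref{lem:universal}, $x_i(z_i)$ is now bounded, and hence so is the distance from $z_i$ to $\Sigma$.

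By Lemma \ref{lem:regularity} and the compactness theorem for manifolds with boundary (see \cite[\S3]{AKKLT}), a subsequence of $(\oM_i,\og_i,x_i,z_i)$ converges smoothly in the pointed sense to a complete limit. The limit of $x_i$ is positive in the interior by Lemma \ref{lem:universal}.

We check the hypotheses of Proposition \ref{prop:liouville}. By Lemma \ref{lem:shortcut}, boundary points at bounded distance from $z_i$ are at bounded intrinsic distance from one another. So the boundary of the limit is a single plane, and (i) holds by the same lemma. Condition (ii) follows from Lemma \ref{lem:regularity}. Condition (iii) holds because $\Phi_i\ge m_i^{-2}\min K_{\gamma_i}\to0$. Thus $\Psi$, $\Phi$ and $\oRic$ vanish on the limit. This contradicts the normalization at $z_i$ and proves \eqref{eq:C0}.

The theorem now follows from Lemma \ref{lem:regularity} within distance $1$ of $\Sigma$, and from Lemma \ref{lem:universal} elsewhere. \qed

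\subsection{Compactness for spherical boundaries}

\begin{proposition}\label{prop:V}
Let $\mathcal K$ be a $C^\infty$-compact set of metrics on $\Sph^2$. Then every static filling of a metric in $\mathcal K$ satisfies $V\ge c(\mathcal K)>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hadamard}, $(M,\hat g)$ is a Cartan--Hadamard manifold. Let $o\in M$ satisfy $V(o)\le1$. Let $S_\varrho$ be the $\hat g$-sphere of radius $\varrho$ about $o$, with unit normal $\omega$ and $\hat g$-area $a(\varrho)$. Since $|dV|_{\hat g}<\sqrt3$, on $S_\varrho$ we have
\[
V\le\sqrt3\,r,\qquad\text{where } r=\varrho+r_0,\quad r_0=V(o)/\sqrt3.
\]
The second variation of area, the Gauss equation and the Gauss--Bonnet theorem give
\[
a''=8\pi+\int_{S_\varrho}\big(\Ric_{\hat g}(\omega,\omega)-R_{\hat g}\big).
\]
By \eqref{eq:hat}, the integrand is at least $(12-2|X|^2)V^{-2}\ge6V^{-2}\ge2r^{-2}$. Therefore
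\[
\big(r^4(a/r^2)'\big)'=r^2a''-2a\ge8\pi r^2.
\]
Integrating twice from $\varrho=0$, where $a=a'=0$, we find
\begin{equation}\label{eq:area}
a(1)\ge\frac{8\pi}3\Big(\log\frac1{r_0}-\frac13\Big).
\end{equation}

By \eqref{eq:C0} and Lemma \ref{lem:regularity}, there is $s_1=s_1(\mathcal K)>0$ such that $V>3$ on the collar $\{s\le s_1\}$, and the surface $\Gamma=\{s=s_1\}$ has $\hat g$-area at most $C(\mathcal K)$. On the closed unit $\hat g$-ball about $o$ we have $V\le1+\sqrt3<3$, so this ball misses the collar. Every ray from $o$ therefore crosses $\Gamma$ after crossing $S_1$. The nearest point projection onto the ball is $1$-Lipschitz, and it maps $\Gamma$ onto $S_1$. So $a(1)\le C(\mathcal K)$, and \eqref{eq:area} bounds $V(o)$ from below.
\end{proof}

We say that fillings $(M_i,g_i,V_i)$ \emph{converge smoothly} to a filling $(M,g,V)$ if there are diffeomorphisms $F_i:\oM\to\oM_i$ such that $F_i^*\og_i\to\og$ and $F_i^*x_i\to x$ in $C^\infty(\oM)$, and such that $F_i$ is the identity in Fermi coordinates on a fixed collar $[0,s_0]\times\Sigma$.

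\begin{corollary}\label{cor:compact}
Suppose $\gamma_i\to\gamma$ smoothly on $\Sph^2$. Then any sequence of static fillings of the $\gamma_i$ has a subsequence that converges smoothly to a static filling of $\gamma$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:V} and Lemma \ref{lem:universal}, the diameters of $(\oM_i,\og_i)$ are bounded. By \eqref{eq:C0} and Lemma \ref{lem:regularity}, after passing to a subsequence there are diffeomorphisms $F_i:\oM\to\oM_i$ along which $\og_i$ and $x_i$ converge smoothly. The limit of $x_i$ is a boundary defining function by Lemma \ref{lem:universal}.

The boundary restrictions of the $F_i$ subconverge smoothly to an isometry onto $(\Sph^2,\gamma)$. We use it to identify $\partial\oM$ with $\Sph^2$. On a fixed collar, $F_i$ then converges smoothly to the identity in Fermi coordinates. Interpolating with a cutoff function makes it equal to the identity on a smaller collar.
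\end{proof}

\section{Existence and uniqueness}\label{sec:main}

\subsection{Deformations of static fillings}

We use the perturbation theory of Graham--Lee \cite{GL}, Biquard \cite{Biquard} and Lee \cite{Lee}, restricted to static tensors; compare \cite{ACD2}. Write $C^{k,\alpha}_\delta=x^\delta C^{k,\alpha}(\Sph^1\times M,\bg)$. We need two published results about a conformally compact Einstein $4$-manifold.
\begin{enumerate}[label=(F\arabic*)]
\item \cite[Theorem C, Propositions D and E]{Lee}. Suppose the compactification is smooth and $0<\delta<3$. Then $L:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta$ is Fredholm. Its kernel is the $L^2$ kernel, and its range is the $L^2$-orthogonal complement of that kernel. On vector fields, $\Delta-3$ is an isomorphism between the corresponding spaces.
\item \cite[Theorem A]{CDLS}. Suppose the compactification is $C^2$ and the conformal infinity has a smooth representative $G_0$. Then there is a $C^1$ collar diffeomorphism, equal to the identity on the boundary, that puts the metric in the form $\rho^{-2}(d\rho^2+G_\rho)$, with $G_\rho$ smooth up to $\rho=0$.
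\end{enumerate}

By Theorem \ref{thm:symmetry}(a), the $O(2)$-average of every element of the $L^2$ kernel is zero. So static tensors are orthogonal to this kernel. By (F1) and averaging,
\begin{equation}\label{eq:iso}
L:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta\ \text{ is an isomorphism on static tensors for }0<\delta<3.
\end{equation}

\begin{proposition}\label{prop:local}
Let $(M,g,V)$ be a static filling of $(\Sigma,\gamma)$, and suppose $\gamma_i\to\gamma$ smoothly. Then:
\begin{enumerate}[label=(\alph*)]
\item For large $i$, there are static fillings $(M,g_i,V_i)$ of $\gamma_i$, with the same topological compactification, such that $|g_i-g|_g\to0$ and $V_i/V\to1$ uniformly on $M$.
\item If two sequences of static fillings of the $\gamma_i$ both converge smoothly to $(M,g,V)$, then their terms are equivalent for large $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a reference metric $\bg_0$, put $\beta_{\bg_0}(\bk)=-\dv_{\bg_0}\bk+\frac12d\tr_{\bg_0}\bk$ and
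\[
\mathcal Q_{\bg_0}(\bk)=\Ric(\bg')+3\bg'+\delta^*_{\bg'}\beta_{\bg_0}(\bk),\qquad \bg'=\bg_0+\bk,
\]
where $\delta^*$ is the symmetrized covariant derivative. The linearization of $\mathcal Q_{\bg}$ at $0$ is $-\frac12L$.

(a) Let $\chi(s)$ be a cutoff function supported in a Fermi collar and equal to $1$ near $\Sigma$. Let $K_i$ be the curvature of $\gamma_i$. Define
\[
\og_i^0=\og+\chi\big((1-K_is^2)\gamma_i-(1-Ks^2)\gamma\big),\qquad x_i^0=x-\tfrac16\chi\,(K_i-K)s^3,
\]
and $\bg_i^0=(x_i^0)^{-2}(dt^2+\og_i^0)$. For any metric $x^{-2}\tilde g$ in dimension four,
\[
\Ric(x^{-2}\tilde g)+3x^{-2}\tilde g=\Ric(\tilde g)+\frac{2\tilde\nabla^2x}x+\Big(\frac{\tilde\Delta x}x+\frac{3(1-|\tilde\nabla x|^2)}{x^2}\Big)\tilde g.
\]
The pair $(\og_i^0,x_i^0)$ satisfies \eqref{eq:expansion} with $\gamma_i$ in place of $\gamma$. So for $\bg_i^0$ the right side is smooth up to the boundary, where it equals $2K_i\og_i^0-2K_i\og_i^0+(-3K_i+3K_i)\tilde g=0$. It also tends to zero smoothly as $i\to\infty$. Hence $\mathcal Q_{\bg_i^0}(0)\to0$ in $C^{2,\alpha}_3$.

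Fix $\delta\in(2,3)$. The linearizations of $\mathcal Q_{\bg_i^0}$ at $0$ converge to $-\frac12L$ in operator norm, and the nonlinear terms are uniformly quadratic. By \eqref{eq:iso} and the contraction principle, there are static tensors $\bk_i\to0$ in $C^{4,\alpha}_\delta$ with $\mathcal Q_{\bg_i^0}(\bk_i)=0$.

Let $\bg_i=\bg_i^0+\bk_i$ and $\omega=\beta_{\bg_i^0}(\bk_i)$. The Bianchi identity for $\bg_i$ gives $\Delta\omega+\Ric(\omega)=0$. Since $\Ric(\bg_i)<0$ and $\omega$ decays, the maximum principle gives $\omega=0$. So $\bg_i$ is Einstein. Being static, it has the form $V_i^2dt^2+g_i$.

Since $\delta>2$, the metric $\bg_i$ has a $C^2$ compactification, and (F2) applies with $G_0=dt^2+\gamma_i$. The normal form in (F2) is uniquely determined by $\bg_i$ and $G_0$, so it is $O(2)$-invariant. With the smooth structure that it defines near the boundary, $(M,g_i,V_i)$ is a static filling of $\gamma_i$.

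(b) Pull both sequences back to $\Sph^1\times M$, and call the resulting Einstein metrics $\bg_i$ and $\bg_i'$. Their compactifications agree along the boundary and have the same smooth limit. So $\bg_i'-\bg_i\to0$ in $C^{k,\alpha}_1$ for every $k$.

For a small static vector field $Y\in C^{5,\alpha}_1$, let $\varphi_Y$ be the diffeomorphism $z\mapsto\exp_zY(z)$, defined using $\bg$. The maps
\[
Y\longmapsto\beta_{\bg_i}(\varphi_Y^*\bg_i'-\bg_i)\in C^{3,\alpha}_1
\]
are uniformly $C^1$ near $0$. Their values at $0$ tend to zero, and their derivatives at $0$ tend to $3-\Delta$. By (F1), they have static zeros $Y_i\to0$.

Now $\bk_i=\varphi_{Y_i}^*\bg_i'-\bg_i$ tends to zero in $C^{4,\alpha}_1$, and $\mathcal Q_{\bg_i}(\bk_i)=0=\mathcal Q_{\bg_i}(0)$. By \eqref{eq:iso}, for large $i$ the map $\mathcal Q_{\bg_i}$ is injective on a fixed ball of static tensors. Hence $\bk_i=0$. The diffeomorphism $\varphi_{Y_i}$ commutes with $O(2)$, preserves $t$, and moves points by a bounded $\bg$-distance. It therefore induces an equivalence of the two fillings.
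\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $\lambda\in[0,1]$, let $\gamma_\lambda=(1-\lambda)g_{\Sph^2}+\lambda\gamma$. The set of $\lambda$ for which $\gamma_\lambda$ has a static filling contains $0$. It is open by Proposition \ref{prop:local}(a) and closed by Corollary \ref{cor:compact}. This proves existence.

Let $I$ be the set of $\lambda$ for which $\gamma_\lambda$ has two inequivalent static fillings. We claim that $I$ is closed and open.

Let $\lambda_i\in I$ converge to $\lambda$, and choose two inequivalent fillings for each $i$. By Corollary \ref{cor:compact}, both sequences subconverge smoothly to fillings of $\gamma_\lambda$. An equivalence between the limits would be an isometry of their optical metrics, so it would be smooth up to the boundary and would preserve Fermi coordinates. Both sequences would then converge smoothly to the same filling, contrary to Proposition \ref{prop:local}(b). So $\lambda\in I$, and $I$ is closed.

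Now let $\lambda\in I$, with inequivalent fillings $(M,g,V)$ and $(M',g',V')$. Suppose that $\lambda_i\to\lambda$ and $\lambda_i\notin I$. Proposition \ref{prop:local}(a) deforms both fillings to fillings of $\gamma_{\lambda_i}$, and these must be equivalent. We obtain homeomorphisms $F_i:\oM\to\oM{}'$ that fix $\Sph^2$ pointwise. Their bi-Lipschitz constants with respect to $\og$ and $\og'$ tend to $1$, and $x'\circ F_i-x\to0$ uniformly. By the Arzel\`a--Ascoli theorem, they subconverge to an isometry that fixes $\Sph^2$ and preserves $x$. This isometry is an equivalence, which is a contradiction. So $I$ is open.

By Corollary \ref{cor:round}, $0\notin I$. Hence $I$ is empty, which proves uniqueness. Lemma \ref{lem:hadamard} gives $M\cong\R^3$. Finally, changing the identification $\partial\oM=\Sph^2$ by an isometry of $\gamma$ gives another filling of $\gamma$. By uniqueness, that isometry extends. \qed

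\end{document}
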